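\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
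\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\bv}{\mathbf v}
\newcommand{\bT}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\title{On intrinsic homological mirror symmetry for maximal degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A maximally unipotent degeneration of projective Calabi--Yau manifolds has a candidate mirror $Y$, the Proj of the fixed point Floer cohomology of the iterated monodromy. Bai and Haney embed $\Perf(Y)$ in the Fukaya category of a fiber that contains a tropical Lagrangian section, and they find such sections in certain toric degenerations. We treat all maximally unipotent degenerations, assume no section, and obtain an equivalence: over the smooth locus of $Y$, the Fukaya category is the derived category of sheaves twisted by a Brauer class. In particular, homological mirror symmetry holds, up to this twist, whenever $Y$ is smooth. The section is replaced by the image of a vanishing torus under the global monodromy of the moduli space.
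\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homological mirror symmetry, as proposed by Kontsevich~\cite{Kon}, predicts that the Fukaya category of a Calabi--Yau manifold $X$ is the derived category of coherent sheaves on a mirror variety. The conjecture does not say how to find the mirror. One is expected when $X$ is a fiber of a maximally unipotent degeneration, and Gross and Siebert~\cite{GS} construct a candidate from any such degeneration. The existing proofs for closed simply connected manifolds, however, use special geometry, such as an ambient toric variety~\cite{SeiQ,She,GHHPS} or an almost toric fibration on a K3 surface~\cite{HK}.

Perutz and Siebert proposed a general approach through the symplectic monodromy $\phi\colon X\to X$ of the degeneration. Let $\Lambda$ be the universal Novikov field over $\C$, and set
\[
R=\bigoplus_{d\ge0}HF^0(X,\phi^d;\Lambda),\qquad Y=\Proj R .
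\]
Bai and Haney~\cite[Theorem 2.6]{BH} construct a fully faithful functor from $\Perf(Y)$ to the Fukaya category under two assumptions. The first, that $R$ is commutative, has since been proved by Krutowski~\cite{Kru}. The second is that $X$ contains a \emph{tropical Lagrangian section}. Their main theorem~\cite[Theorem 1.2]{BH} verifies it for toric degenerations with strongly semi-simple singularities, positive real gluing data and a suitable resolution. Generation is left open unless $Y$ is smooth.

Sections need not exist, even for K3 surfaces, and in their absence one expects a Brauer class on the mirror. Allowing for this, the expectation in~\cite[Remark 2.8]{BH} takes the following form. We write $\cF$ for the split-closed derived Fukaya category of $X$.

\begin{conjecture}\label{conj}
For every maximally unipotent degeneration, $\cF$ is a twisted noncommutative crepant resolution of $Y$. In particular, it is homologically smooth, and over the smooth locus of $Y$ it is a derived category of twisted sheaves.
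\end{conjecture}

We prove the last assertion in general, and the whole conjecture when $Y$ is smooth. Our conventions, and the general properties of Fukaya categories that we take as input, are in \S\ref{sec:mirror} and \S\ref{sec:found}. Elements of $R_d$ act on $\cF$ as natural transformations $\id\to\phi^d$. Each maximal simplex $\sigma$ of the essential skeleton determines a vanishing Lagrangian torus $T_\sigma\subset X$.

\begin{theorem}\label{main}
Let $\mathcal X^\circ\to\mathbb D^\circ$ be any polarized maximally unipotent degeneration of strict Calabi--Yau $n$-folds, $n\ge2$. The smooth locus $U\subset Y$ is dense, and there are a class $\alpha\in\Br(U)$ and a $\Lambda$-linear exact functor
\[
\rho\colon\cF\longrightarrow D^b(U,\alpha),\qquad \rho\circ\phi\simeq\cO(1)\otimes\rho ,
\]
with the following properties.
\begin{itemize}
\item[(i)] Let $\cN\subset\cF$ consist of the objects on which every homogeneous element of $R_{>0}$ vanishing on $Y\setminus U$ acts nilpotently. Then $\rho$ identifies the idempotent completion of $\cF/\cN$ with $D^b(U,\alpha)$.
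\item[(ii)] The complexes in $D^b(U,\alpha)$ with proper support embed fully faithfully in $\cF$, by a functor $\iota$ with $\rho\iota\simeq\id$.
\item[(iii)] Each $\rho(T_\sigma)$ is a shifted skyscraper sheaf at a point $y_\sigma$, and every component of $U$ contains such a point. The rank of $\rho(K)$ at $y_\sigma$ is $\pm\chi(T_\sigma,K)$.
\item[(iv)] If $\chi(T_\sigma,K)\ne0$ for all $\sigma$, then the objects $\phi^dK$, $d\in\Z$, split-generate $\cF/\cN$. There is always a Lagrangian torus $K$ with this property.
\end{itemize}
\end{theorem}

It follows that singularities of $Y$ are the only obstruction to homological mirror symmetry in its polarized, twisted form.

\begin{theorem}\label{smooth}
In the setting of Theorem~\ref{main}, the following are equivalent.
\begin{itemize}
\item[(a)] $Y$ is smooth.
\item[(b)] There is an equivalence $\cF\simeq D^b(Y',\alpha')$, with $Y'$ smooth and projective, that takes $\phi$ to the tensor product with an ample line bundle.
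\end{itemize}
When they hold, $Y'\cong Y$, the functor $\rho\colon\cF\to D^b(Y,\alpha)$ is an equivalence, and the closed-open map $QH^*(X)\to HH^*(\cF)$ is an isomorphism.
\end{theorem}

In the cases studied by Bai and Haney the twist disappears, and we obtain generation away from the singularities.

\begin{corollary}\label{cor}
Suppose that $X$ contains a tropical Lagrangian section $L_0$, as it does for the toric degenerations of~\cite[Theorem 1.2]{BH}. Then $\alpha=0$, and the Lagrangians $\phi^dL_0$ split-generate $\cF/\cN$, whose idempotent completion is $D^b\mathrm{Coh}(U)$.
\end{corollary}

\begin{remark}
We do not prove that $\cF$ is homologically smooth when $Y$ is singular, so Conjecture~\ref{conj} remains open in that case. Nor do we determine when $Y$ is smooth. Unlike~\cite{BH}, we work only in characteristic zero.
\end{remark}

The next section sets up the argument and reduces these results to three local statements.

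\section{Constructing the mirror functor}\label{sec:construct}

\subsection{The mirror}\label{sec:mirror}
We adopt the setting of~\cite[\S2]{BH}. After a finite base change, the degeneration has a projective semistable model $\mathscr X\to\mathbb D$ with an integral symplectic form. Its central fiber $\mathbf D=\bigcup D_i$ has connected strata, and $K_{\mathscr X}+\mathbf D=\sum a_iD_i$ with $a_i\ge0$. The components with $a_i=0$ are called \emph{good}, and their dual complex $\Sigma$ is the essential skeleton. We take $X=X_t$, and $\phi$ is the regularized monodromy, graded by the relative volume form. The Novikov variable is $q$, and $\Lambda_+\subset\Lambda_0\subset\Lambda$ are the maximal ideal and the valuation ring.

Put $H^k_d=HF^k(X,\phi^d;\Lambda)$ and $H^k=\bigoplus_{d\ge0}H^k_d$, so that $R=H^0$. The ring $H^*$ is graded commutative~\cite[Theorem 1.1]{Kru}. We use the following results of~\cite[Theorem 2.15, \S\S4--5, Appendix B]{BH}; for the index formula see also~\cite{GP,McL}.

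\begin{theorem}[Bai--Haney]\label{BH}\hfill
\begin{itemize}
\item[(a)] For $d\ge1$, the fixed locus of $\phi^d$ is a union of connected Morse--Bott families $F_\bv$. They are indexed by the nonnegative integer vectors $\bv$ with $\sum v_i=d$ whose support defines a stratum of $\mathbf D$. After a small perturbation, $F_\bv$ contributes the critical points of a Morse function depending only on that support, in degree $2\sum a_iv_i$ plus the Morse index. If the stratum is a point, $F_\bv$ is an $n$-torus.
\item[(b)] For $\bv$ supported on a simplex of $\Sigma$, let $\vartheta_\bv$ be the minimum on $F_\bv$, weighted by the action of its canonical capping disk. For fixed $d$ these actions tend to $0$ with $t$. The $\vartheta_\bv$ form a basis of a $\C[\![q]\!]$-algebra $R_\phi$ with $R_\phi\otimes\Lambda=R$. The quotient $R_\phi/q$ is the Stanley--Reisner ring of $\Sigma$, and $\vartheta_\bv$ reduces to a nonzero multiple of the monomial with exponent $\bv$.
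\item[(c)] The $n$-dimensional complex $\Sigma$ and all its links have the rational homology of spheres of the expected dimensions.
\end{itemize}
\end{theorem}

By (c) and~\cite[II.5]{Sta}, the Stanley--Reisner ring is Gorenstein with $a$-invariant zero. By flatness, $R$ is reduced, Cohen--Macaulay of dimension $n+1$ and generated in degree one, and $\omega_Y\cong\cO_Y$. In particular $U$ is dense. We do not assume that $Y$ is irreducible.

\begin{lemma}\label{count}
We have $H^k=0$ for $k<0$. For each $k\ge0$ there is a constant $\gamma$ such that
\[
\dim H^k_d\le\tbinom nk\dim R_d+\gamma(1+d)^{n-1}\qquad(d\ge0).
\]
\end{lemma}

\begin{proof}
We count generators using Theorem~\ref{BH}(a). None has negative degree. In degree $k$, the entries $v_i$ with $a_i>0$ are bounded. Hence the vectors $\bv$ involving at most $n$ good components contribute at most a constant times $(1+d)^{n-1}$ generators. Every other $F_\bv$ is a torus with $\bv$ supported on $\Sigma$. It contributes $\binom nk$ generators, and one basis element of $R_d$.
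\end{proof}

\subsection{Fukaya categories and graphs}\label{sec:found}
All categories and functors are $\Lambda$-linear and derived. We write $\hom$ for morphism complexes and $\Hom^*$ for their cohomology. We use the Fukaya category of graded spin Lagrangians with bounding cochains~\cite{FOOO,AFOOO,Fuk}, rather than the relative version in~\cite{BH}.

Let $\cD=\Ind\cF$, and let $\End(\cD)$ be the category of colimit-preserving endofunctors, that is, of bimodules. Its compact objects form the category $\cP$ split-generated by the functors $\hom(K,-)\otimes K'$. Let $\cB$ be the split-closed derived Fukaya category of $X^-\times X$. Let $\Gamma_d\in\cB$ be the graph of $\phi^d$, and $\Delta=\Gamma_0$. We use three general properties, none of which involves a degeneration.

\begin{itemize}
\item[(F1)] The categories $\cF$ and $\cB$ are proper, with Serre functors $[n]$ and $[2n]$. Graded symplectomorphisms act on them. The Euler pairing of two Lagrangians is their intersection number, up to sign~\cite{FOOO,AFOOO}.
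\item[(F2)] Products of Lagrangians give a fully faithful functor $\cP\to\cB$. The restricted Yoneda functor $\Phi\colon\Ind\cB\to\Ind\cP=\End(\cD)$ sends $\Gamma_d$ to $\phi^d$. Both are compatible with symplectomorphisms of the factors and with Hamiltonian isotopies. These are the K\"unneth and correspondence functors of~\cite{Fuk}.
\item[(F3)] For $d\ge0$, folding identifies $\Hom^*(\Gamma_a,\Gamma_{a+d})$ with $H^*_d$, composition with the pair of pants product, and $\Phi$ with the twisted closed-open map $\CO$; see~\cite[\S3]{SeiF}, \cite{GanT} and~\cite[\S4.4]{JYZ}. For any Lagrangian brane $K$, obstructed or not, $\CO(\theta)$ is a Hochschild cocycle of the curved algebra $CF(K)$ with coefficients in $CF(K,\phi^dK)$. It counts disks with one interior puncture, weighted by their energy.
\end{itemize}

\begin{remark}
These properties are inputs and are not reproved here. The cited constructions treat finite collections of Lagrangians and prove independence of choices; we pass to the union. In (F3) we identify, as is customary, counts of the same curves that the references make with different perturbation schemes. Our results hold for any model of the Fukaya category with properties (F1)--(F3), and they should be read in that sense.
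\end{remark}

We regard $\Ind\cP$ as a full subcategory of $\Ind\cB$, so that $\Phi$ is right adjoint to the inclusion.

\begin{lemma}\label{ff}
The functor $\Phi$ is fully faithful on morphisms whose source or target lies in $\cP$.
\end{lemma}

\begin{proof}
For $B\in\Ind\cB$, the cone $C$ of $\Phi B\to B$ satisfies $\hom(\cP,C)=0$. Serre duality gives $\hom(C,\cP)=0$.
\end{proof}

\subsection{Localization}
For $a\le b$, the complex $\hom(\Gamma_a,\Gamma_b)$ has no negative cohomology. Truncation therefore gives a colimit-preserving functor on the derived category of graded $R$-modules,
\[
j\colon D(\gr R)\to\Ind\cB,\qquad R(d)\mapsto\Gamma_d .
\]
It intertwines the grading shift with the action of $1\times\phi$.

Conjugation by $\phi$ is a ring automorphism of $R$ that is trivial on $R_1$~\cite[Proposition 2.1]{Kru}, and hence trivial. So the transformations $r\colon\id\to\phi^d$ given by $r\in R_d$ commute with $\phi$. Thus $\bigoplus_d\Hom^*(K,\phi^dM)$ is a graded $R$-module, on which precomposition and postcomposition with $r$ agree.

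For $s\in R_e$ with $e>0$, put
\[
O_s=R_{(s)},\quad U_s=\Spec O_s,\quad \Delta_s=j(R[1/s]),\quad \lambda_s=\Phi(\Delta_s)=\colim_m\phi^{me}.
\]
For $K\in\cF$, replacing $M$ by $\lambda_sM$ inverts $s$ in the module above. Hence $\lambda_s$ is the projection onto the subcategory $\cD_s\subset\cD$ on which $s$ is invertible. Its kernel is generated by the cones $K/s$ of $s$ on objects of $\cF$ (compare~\cite{BIK,JYZ}). Let $\cF_s$ be the category of compact objects of $\cD_s$. There is a ring map $O_s\to HH^0(\cF_s)$.

Our first local statement contains all of the geometry that we add to~\cite{BH}.

\begin{proposition}\label{tori}
For each maximal simplex $\sigma$ of $\Sigma$, the torus $T=T_\sigma$ supports an object of $\cF$, and there is a closed point $y=y_\sigma\in Y$, such that:
\begin{itemize}
\item[(i)] $\Hom^*(T,T)$ is the exterior algebra on $V=\Hom^1(T,T)$, and $\dim V=n$.
\item[(ii)] A homogeneous $s\in R$ is invertible on $T$ if and only if $s(y)\ne0$. The resulting Hochschild class of $x\in\cO_{Y,y}$ on $T$ has length zero component $x(y)$. The length one components $V\to\Lambda$ of these classes span $V^\vee$.
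\item[(iii)] The points $y_\sigma$ lie in $U$, and every component of $Y$ contains one.
\item[(iv)] There is an object $L\in\cF$, supported on a torus, with $\chi(T_\sigma,L)\ne0$ for all $\sigma$.
\end{itemize}
\end{proposition}

Call a homogeneous $s$ a \emph{chart} if it is divisible by an element of $R_1$ and vanishes at no $y_\sigma$. Call it a \emph{smooth chart} if also $U_s\subset U$. Charts cover $Y$, smooth charts cover $U$, and both classes are closed under products. For a chart $s$ we have $\phi\simeq\id$ on $\cD_s$, and $D(\gr R[1/s])=D(O_s)$.

\begin{proposition}\label{diag}
Let $s$ be a smooth chart. Then some power $s^m\colon\Delta\to\Gamma_{me}$ factors through an object of $\cP$. Moreover $\Delta_s\in\Ind\cP$, and $\CO$ induces an isomorphism $H^*_{(s)}\cong HH^*(\cF_s)$.
\end{proposition}

\subsection{Gluing}\label{sec:glue}
Choose smooth charts $s_1,\dots,s_l$ covering $U$. The objects of $\cD$ killed by all $\lambda_{s_i}$ are generated by the iterated cones $K/s_1/\cdots/s_l$, and the compact ones form $\cN$. Let $\cD_U$ be the quotient, which we identify with the right orthogonal of $\cN$. By~\cite{Nee}, its compact objects form the idempotent completion of $\cF/\cN$.

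The projection onto $\cD_U$ is the finite \v Cech limit of the functors $\lambda_s$, where $s$ runs over products of distinct $s_i$. By Proposition~\ref{diag} and Lemma~\ref{count}, the complexes of natural transformations between the $\phi^d$ on $\cD_U$ therefore have no negative cohomology. Their nonpositive truncations form an ordinary monoidal category. Since $R$ commutes with $\phi$, the assignment $R(d)\mapsto\phi^d$ is a monoidal functor to this category, and it extends by colimits to a monoidal functor $D(\gr R)\to\End(\cD_U)$.

The Koszul complex of the $s_i$ acts by zero. We thus obtain an action of $D_{qc}(U)$ on $\cD_U$, in which $\cO(1)$ acts as $\phi$. For a smooth chart $s$, the restriction of $\cD_U$ to $U_s$ is $\cD_s$. The action functor $D(O_s)\to\End(\cD_s)$ agrees with $\Phi j$, because both come from the same truncation.

\begin{proposition}\label{azumaya}
For a smooth chart $s$, there is an $O_s$-linear equivalence $\cD_s\simeq D(A)$, where $A$ is a derived Azumaya algebra over $O_s$.
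\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
By To\"en's results~\cite{Toe}, a $D_{qc}(U)$-linear category that is locally the category of modules over a derived Azumaya algebra is classified by an element of $H^1_{\text{\'et}}(U,\Z)\times H^2_{\text{\'et}}(U,\mathbb G_m)$. As $U$ is smooth and quasi-projective, this group is $\Br(U)$. So $\cD_U\simeq D_{qc}(U,\alpha)$. Passing to compact objects gives $\rho$ and proves (i).

For (ii), let $\cD^{fd}\subset\cD$ consist of the objects $M$ such that $\Hom^*(K,M)$ is finite-dimensional for all $K\in\cF$. A complex $M\in D^b(U,\alpha)\subset\cD_U$ with proper support lies in $\cD^{fd}$, and we must show that it lies in $\cF$. Every functor in $\cP$ maps $\cD^{fd}$ into $\cF$. By Proposition~\ref{diag}, the transformations $s_i^m$ therefore vanish on $\cD^{fd}/\cF$ for large $m$. In this quotient $M$ is then a summand of $M/s_1^m/\cdots/s_l^m$, which is zero because $M\in\cD_U$. Hence $M\in\cF$.

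For (iii), note that $T_\sigma\in\cD_U$, so $\rho$ preserves morphisms into $T_\sigma$. By Proposition~\ref{tori}, the complex $\rho(T_\sigma)$ is supported at $y_\sigma$, has no negative self-Ext groups, and has only scalar endomorphisms. It is therefore a shifted skyscraper sheaf. The formula for the rank follows from $\hom(K,T_\sigma)=\hom(\rho K,\rho T_\sigma)$.

In (iv), the complex $\rho(K)$ has nonzero rank everywhere, so it generates over each affine $U_{s_i}$. An object of $\cD_U$ that is right orthogonal to all $\phi^dK$ is then killed by each $\lambda_{s_i}$, and so is zero. Proposition~\ref{tori}(iv) supplies the torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
We begin with an observation. Suppose that $\cF$ has a nonzero orthogonal summand that is homologically smooth. The projection onto it is an object $\Pi\in\cP$ and a summand of $\id=\Phi(\Delta)$. By Lemma~\ref{ff}, $\Pi$ is a summand of $\Delta$. Since $\Hom^0(\Delta,\Delta)=\Lambda$, we get $\Delta\cong\Pi$. So the summand is all of $\cF$, and Lemma~\ref{ff} shows that $H^*_d\cong HH^*(\cF,\phi^d)$ for all $d\ge0$.

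If $Y$ is smooth, then $\iota\colon D^b(Y,\alpha)\to\cF$ is a fully faithful right adjoint of $\rho$. Its image is an orthogonal summand by Serre duality, and the observation applies. Conversely, if (b) holds with line bundle $\mathcal L$, the observation gives $R\cong\bigoplus_dH^0(Y',\mathcal L^d)$, so $Y\cong Y'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A tropical Lagrangian section meets each $T_\sigma$ transversely in one point. So $\rho(L_0)$ has rank $\pm1$ on each component of $U$, and its determinant trivializes $\alpha$. Now apply Theorem~\ref{main}(iv).
\end{proof}

\subsection{Scope and comparisons with other approaches}
Theorem~\ref{main} covers degenerations with no section at all. At a non-standard cusp of the moduli space of polarized K3 surfaces, the vanishing torus pairs with $[\omega]^\perp\subset H_2(X;\Z)$ in $m\Z$ for some $m>1$, so no Lagrangian sphere meets it once. A gerbe on the mirror is predicted there; see~\cite[\S1.3]{HK}.

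Apart from~\cite{BH}, the closest earlier work is that of Pomerleano~\cite{Pom}, who relates wrapped Fukaya categories of log Calabi--Yau varieties containing a homological section to crepant resolutions of $\Spec SH^0$. Generation by resolving the diagonal goes back to~\cite{AS,Abo,GanT}. The automatic generation theorems of~\cite{PS,Gan} start from a smooth subcategory of $\cF$, which is not given here.

Solomon~\cite{Sol} proved unobstructedness of torus fibers using an anti-symplectic involution; we use the elements of $R$ instead. Our length one computation is a variant of Tonkonog's~\cite{Ton}. The count in \S\ref{sec:points} is modeled on the asymptotic estimates of Koszul homology used for the homological conjectures in commutative algebra~\cite{Rob}.

\subsection{Organization}
Proposition~\ref{tori} is proved in \S\ref{sec:tori}. The remaining sections are algebraic: \S\ref{sec:diag} proves Proposition~\ref{diag}, and \S\ref{sec:az} proves Proposition~\ref{azumaya}. Two auxiliary lemmas are placed in appendices.

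\part{Floer theory}

\section{Vanishing tori}\label{sec:tori}

\subsection{The local model}
Near the point of $\mathbf D$ corresponding to $\sigma$, the regularization provides Darboux coordinates $x_0,\dots,x_n$ in which $X_t=\{x_0\cdots x_n=t\}$. There $\phi$ rotates $x_i$ through the fraction
\[
u_i=|x_i|^{-2}\Big/\sum_k|x_k|^{-2}
\]
of a full turn~\cite[\S2.2]{BH}. The vanishing torus is $T=\{|x_0|=\dots=|x_n|\}\subset X_t$. It has Maslov class zero, and we fix a grading and a spin structure. Loops in $T$ bound disks of area zero in the coordinate ball, so all disks with boundary on $T$ have integral area.

Let $d$ be a multiple of $n+1$. In action-angle coordinates centered on $T$, the map $\phi^d$ is the time-one map of a function $h(p)$ of the action variables, with $h(0)=0$ and $dh(0)=0$. Its Hessian is definite, because $u$ is the Gauss map of the strictly convex hypersurface $\prod|x_i|^2=|t|^2$ in the coordinates $|x_i|^2$. The fixed tori are $\{dh=w\}$ for $w\in H_1(T;\Z)$. Their minima have degree zero. Thus $h$ is convex, in the convention where the Floer complex of a small Hamiltonian is its Morse cochain complex.

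Let $G\ge0$ be the Legendre transform of $h$. Let $e_1,\dots,e_n$ be a basis of $H_1(T;\Z)$, and put $e_0=0$. Fix $d$ so large that the $e_i$ lie in the interior of a compact sublevel set of $G$. By homogeneity of the model, one $d$ works for all small $t$.

\subsection{Leading terms of the closed-open map}
We use canonical models~\cite{FOOO}. The curved algebra $CF(T)$ and its bimodule $CF(T,\phi^dT)$ both have underlying module $H^*(T;\Lambda_0)$. Modulo $\Lambda_+$, they are a minimal model for the cochains on $T$ and its diagonal bimodule. We write $c^k$ for the length $k$ component of a Hochschild cochain $c$, and $\iota_w$ for contraction with $w\in H_1(T)$.

\begin{lemma}\label{leading}
After a Hamiltonian isotopy of $\phi^d$ fixing $T$, there are $\theta_0,\dots,\theta_n\in R_d$ whose cocycles $c_i=\CO(\theta_i)$ are defined over $\Lambda_0$ and satisfy
\[
c_i^0\equiv1,\qquad c_i^1\equiv\pm\iota_{e_i}\pmod{\Lambda_+}.
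\]
\end{lemma}

\begin{proof}
Choose $a<a'<a''$ such that $G(e_i)<a$ for all $i$, the set $\{G\le a''\}$ is compact, and $\{a\le G\le a''\}$ contains no lattice point. For small $\varepsilon>0$, let $\chi$ be a convex increasing function with slope $\varepsilon$ on $[0,a]$ that equals the identity on $[a',\infty)$. Replace $h$ by the Legendre transform of $\chi\circ G$.

This is a compactly supported change, and the new Hamiltonian is strictly convex. It has one fixed torus for each $w$, as before, with the same indices. For $G(w)\le a$, the action of this torus relative to $T$ is $\varepsilon G(w)$. The Floer complex still has no generators of negative degree and has $\dim R_d$ generators of degree zero. So all of the latter are cocycles. Let $\theta^w$ be the one on the torus of slope $w$.

On the collar corresponding to $a'\le G\le a''$, the Hamiltonian is independent of $\varepsilon$ and has no one-periodic orbits. By the crossing energy estimate~\cite[\S3]{Hein}, a Floer curve that crosses the collar has energy at least some $\hbar>0$ independent of $\varepsilon$. We take $\hbar\le1$, so that nonconstant bubbles also have energy at least $\hbar$. Choose $\varepsilon a<\hbar$. A punctured disk asymptotic to $\theta^w$ that does not cross the collar has energy $\varepsilon G(w)$, by exactness. Hence, for $G(w)\le a$, the cocycle $q^{-\varepsilon G(w)}\CO(\theta^w)$ is defined over $\Lambda_0$, and its reduction $\bar c$ is the corresponding count in $T^*T$.

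By Viterbo's theorem~\cite{AboV}, $SH^0(T^*T)=\C[H_1(T;\Z)]$, and the orbit of slope $w$ of a convex Hamiltonian represents a nonzero multiple of the monomial $z^w$. This is a unit and $\CO$ is a unital ring map, so $\bar c^{\,0}$ is a nonzero scalar. The boundary of every curve counted is homotopic to the orbit, so the divisor axiom gives $\bar c^{\,1}(b)=\pm\langle b,w\rangle\bar c^{\,0}$ for $b\in H^1(T)$. Finally, the cocycle equation says that $\bar c^{\,1}$ is a derivation of $H^*(T)$. So $\bar c^{\,1}=\pm\bar c^{\,0}\iota_w$. Take $\theta_i$ to be a suitable multiple of $\theta^{e_i}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tori}(i) and (ii)]
Deform all operations by $b\in H^1(T;\Lambda_+)$. Write $\mathfrak m_0^b\in H^2(T;\Lambda_+)$ for the curvature, and $\delta^b$ for the bimodule operation with no algebra inputs. Then $c_i^{0,b}=\nu_i\cdot1$ with $\nu_i\in1+\Lambda_+$. The length zero part of the cocycle equation reads
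\[
\nu_i^{-1}c_i^{1,b}(\mathfrak m_0^b)=\pm\delta^b(1),
\]
and the right side is independent of $i$. So $\mathfrak m_0^b$ is killed by the operators $\nu_i^{-1}c_i^{1,b}-\nu_0^{-1}c_0^{1,b}$, which reduce to $\pm\iota_{e_i}$. If $\mathfrak m_0^b$ were nonzero, its leading coefficient would be a nonzero two-form killed by every contraction. Therefore $\mathfrak m_0^b=0$ for every $b$.

We make $T$ an object using $b=0$. The linear and quadratic terms of the identity $\mathfrak m_0^b=0$ say that $\mathfrak m_1(b)=0$ and $\mathfrak m_2(b,b)=0$ on $H^1$. Products of degree one classes span $H^*(T;\Lambda_0)$, by Nakayama's lemma. Thus $\mathfrak m_1=0$, and (i) follows.

Multiplication by the closed morphism $c_0^0$ is the identity modulo $\Lambda_+$, so $\theta_0\colon T\to\phi^dT$ is an isomorphism. Since $R_d$ is spanned by $d$-th powers, some $\ell\in R_1$ is invertible on $T$. The ring map
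\[
R\to\bigoplus_{k\ge0}\Hom^0(T,\phi^kT)=\Lambda[\ell]
\]
defines the point $y$ and gives the first two assertions of (ii). By the Leibniz rule, the length one component of $\theta_i/\theta_0$ is $\pm\iota_{e_i}$ modulo $\Lambda_+$. These components span $V^\vee$.
\end{proof}

\subsection{Locating the points}
\begin{proof}[Proof of Proposition~\ref{tori}(iii)]
Return to the unmodified $\phi^d$, so that $T=F_{\bv_0}$, where $\bv_0$ has equal entries on $\sigma$. Let $\beta_\bv$ be the action of the canonical capping disk of $F_\bv$. Take $t$ so small that $|\beta_\bv|<1/2$ whenever $\sum v_i=d$.

Consider a punctured disk of energy $E\ge0$ that contributes to the length zero component of $\CO(\vartheta_\bv)$. It defines a cylinder in the mapping torus $\mathscr X|_{|t|=\mathrm{const}}$. We close one end with the canonical capping disk. We close the other in the coordinate ball, by a disk with the same area as the cap of $F_{\bv_0}$. Integrality of the symplectic form gives $E+\beta_\bv\in\beta_{\bv_0}+\Z$, and hence $E+\beta_\bv\ge\beta_{\bv_0}$.

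So the value of $\vartheta_\bv$ on $T$ has valuation at least $\beta_{\bv_0}$. For $\bv=\bv_0$ equality holds, since the constant disks contribute $\pm1$. Thus $y$ specializes to a point of $\Proj(R_\phi/q)$ at which the monomial with exponent $\bv_0$ is nonzero. This point lies in the open torus of the component $\mathbb P^n_\sigma$.

The family $\Proj R_\phi$ is smooth along that torus. So $y\in U$, and exactly one component of $Y$ has closure meeting the torus. The closure of any component of $Y$ has an $n$-dimensional special fiber, which contains some $\mathbb P^n_\sigma$. That component then contains $y_\sigma$.
\end{proof}

\subsection{Global monodromy}
\begin{proof}[Proof of Proposition~\ref{tori}(iv)]
Let $N=\log\phi_*$. The top weight quotient $\mathrm{Gr}^W_{2n}$ of the limit mixed Hodge structure on $H^n(X)$ has type $(n,n)$. It is one-dimensional, because $h^{n,0}=1$ and the degeneration is maximally unipotent. Integration over $T_\sigma$ is an $n$-fold residue, so it vanishes on $W_{2n-1}=\ker N^n$~\cite{Ste}. It is nonzero, because the volume form has nonzero residue at a point where only good components meet. Therefore each class $[T_\sigma]$ spans the same line, namely the image of $N^n$ in $H_n(X;\mathbb Q)$.

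The degeneration defines a holomorphic map from $\mathbb D$ to a Hilbert scheme. In the Zariski closure of its image, let $S$ be the open set of smooth points that parametrize smooth varieties. A small punctured disk maps into $S$. By Deligne's theorem~\cite[4.2.6]{Del}, the representation of $\pi_1(S)$ on $H_n(X;\mathbb Q)$ is semisimple.

Fix $T=T_\sigma$, let $W$ be the span of the orbit of $[T]$, and let $W'$ be an invariant complement. Then $N^nW'\subset W\cap W'=0$. Since $N$ is skew for the intersection form, we get $W'\subset\ker N^n=[T]^\perp$. By Poincar\'e duality, $W$ is not contained in $[T]^\perp$. So $\gamma[T]\cdot[T]\ne0$ for some $\gamma\in\pi_1(S)$.

Parallel transport for the Fubini--Study form realizes $\gamma$ by a symplectomorphism $\psi$ of $X$. It admits a grading because $H^1(X;\Z)=0$. Take $L=\psi(T)$.
\end{proof}

\part{The smooth locus of the mirror}

\section{Resolving the diagonal}\label{sec:diag}

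We use $L$ to construct a map $\Omega^n_Y\to\cO_Y$ whose image consists of functions that factor through $\cP$. The vanishing tori show that it is nonzero. Triviality of $\omega_Y$ then forces it to be surjective over $U$.

\subsection{A trace formula}
Let $\mathcal A$ be a dg algebra or category, and $M$ a module whose values have finite-dimensional cohomology. For $v\in HH_n(\mathcal A)$ and $p\in\Ext^n(M,M)=HH^n(\mathcal A,\hom_\Lambda(M,M))$, put
\[
\langle v,p\rangle_M=\operatorname{str}(v\cap p)\in\Lambda .
\]
This pairing is compatible with restriction along dg functors. It is additive over finite filtrations of the pair $(M,p)$, because the supertrace of a filtered map depends only on its associated graded. For a commutative ring $\mathcal A$, it satisfies $\langle xv,p\rangle=\langle v,xp\rangle$.

For $\Psi\in\End(\cD)$, let $\tr(\Psi)=\int^{K\in\cF}\hom(K,\Psi K)$ be the Hochschild chain complex with coefficients in $\Psi$.

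\begin{lemma}\label{trace}
There is a natural isomorphism $\tr(\Psi)[-n]\simeq\hom_{\Ind\cB}(\Delta,\Psi)$. For $M\in\cF$, applying $\Phi$ and evaluating at $M$ gives the map
\[
\tr(\Psi)\longrightarrow\int^K\hom(M,K)^\vee\otimes\hom(M,\Psi K)\simeq\hom(M,\Psi M)[n]
\]
induced by composition and Serre duality.
\end{lemma}

\begin{proof}
All terms preserve colimits in $\Psi$, so it suffices to treat $\Psi=\hom(K,-)\otimes K'$, naturally in $K$ and $K'$. By Lemma~\ref{ff}, Serre duality and the Yoneda lemma,
\begin{align*}
\hom(\Delta,\Psi)&=\int_M\hom(K,M)\otimes\hom(M,K')\\
&=\int_M\hom_\Lambda\bigl(\hom(M,K),\hom(M,K')\bigr)[-n]=\hom(K,K')[-n].
\end{align*}
This is $\tr(\Psi)[-n]$, and the component at $M$ of a morphism $K\to K'$ is composition with it.
\end{proof}

Let $s$ be any chart, and write $O=O_s$ and $L_s=\lambda_sL$. Applying $\Phi j$ to $L$ gives a functor $i\colon\Perf(O)\to\cF_s$ with $i(O)=L_s$. We have $HH_n(\mathcal F_s)=H^{-n}(\tr\lambda_s)$. Using the antisymmetrization map, Lemma~\ref{trace} and the counit $\lambda_s=\Phi\Delta_s\to\Delta_s$, define
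\[
\Theta\colon\Omega^n_O\to HH_n(O)\xrightarrow{\ i_*\ }HH_n(\cF_s)=\Hom^0(\Delta,\lambda_s)\to\Hom^0(\Delta,\Delta_s)=O .
\]
Each arrow is compatible with replacing $s$ by a multiple.

If $s$ is invertible on $M\in\cF$, then $\hom(M,\lambda_sK)=\hom(M,K)$. Lemma~\ref{trace}, restricted along $i$, then gives the following form of the Cardy relation:
\begin{equation}\label{cardy}
\Tr_M\bigl(p\circ\Theta(v)_M\bigr)=\pm\langle v,p\rangle_{\hom(M,L_s)},\qquad p\in\Hom^n(M,M).
\end{equation}
Here $\Tr_M$ is the Serre trace, $O$ acts on $\hom(M,L_s)$ through $i$, and the sign depends only on $n$.

\subsection{Evaluation on a vanishing torus}
Fix $T=T_\sigma$ and $y=y_\sigma$. Let $\widehat O$ be the completion of $O$ at $y$, with maximal ideal $\mathfrak m$.

\begin{lemma}\label{koszul}
There is an object $\bT$ in the localizing subcategory generated by $T$ such that the action of $O$ induces $\Hom^*(\bT,\bT)\cong\widehat O$. The fully faithful contravariant functor $Q\mapsto T_Q=\hom_{\widehat O}(Q,\bT)$ on perfect $\widehat O$-modules sends $\widehat O/\mathfrak m$ to $T$.
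\end{lemma}

\begin{proof}
This is Koszul duality. The localizing subcategory is the category of modules over $\hom(T,T)$. Let $\bT$ be the augmentation module, so that $\hom(T,\bT)=\Lambda$. Then $\hom(\bT,\bT)$ is the dual bar construction. Filter it by word length. The spectral sequence has second page $\Ext_{\wedge V}(\Lambda,\Lambda)=\operatorname{Sym}V^\vee$, which lies in total degree zero. So $\Hom^*(\bT,\bT)$ is a complete filtered algebra in degree zero, with associated graded $\operatorname{Sym}V^\vee$.

Modulo words of length at least two, a Hochschild class acts on $\bT$ through its components of length zero and one. Since $y$ is a smooth point, Proposition~\ref{tori}(ii) shows that $\widehat O\to\Hom^0(\bT,\bT)$ is an isomorphism on associated graded algebras. It is therefore an isomorphism.

Finally, apply $\hom(T,-)$ to the canonical map $T\to T_\Lambda$. We obtain a map of exterior algebras $\wedge V\to\Ext^*_{\widehat O}(\Lambda,\Lambda)$ that is bijective in degree one. So $T\cong T_\Lambda$.
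\end{proof}

\begin{lemma}\label{theta}
The map $\Theta$ is $O$-linear, and it is nonzero at every $y_\sigma$.
\end{lemma}

\begin{proof}
Consider the $(O,\widehat O)$-bimodule $E=\hom(\bT,L_s)$. For perfect $Q$ we have $\hom(T_Q,L_s)=E\otimes_{\widehat O}Q$.

For $x\in\mathfrak m$ we have $\bT[1/x]=0$, as one sees by applying $\hom(T,-)$. So $E$ is derived complete. Its reduction $\hom(T,L)$ is finite-dimensional. Hence $E$ is perfect over $\widehat O$, of rank $r=\chi(T,L)\ne0$.

The two actions of $O$ on $H^*(E)$ agree, because $O$ acts on $\cD_s$ by natural transformations. Each cohomology group of $E$ has a finite free resolution over the regular local ring $\widehat O$. So, as a bimodule, $E$ has a finite filtration by shifts of $\widehat O$, whose signed number is $r$.

Take $Q=\widehat O/\mathfrak m^k$. The object $T_Q$ is an iterated extension of copies of $T$, so \eqref{cardy} applies to it. Additivity of the pairing gives
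\[
\Tr_{T_Q}\bigl(p\circ\Theta(v)\bigr)=\pm r\,\langle v,p\rangle_Q,\qquad p\in\Ext^n_O(Q,Q).
\]
For $k=1$, the pairing on the right is the perfect pairing between $\Omega^n_{Y}|_y$ and $\wedge^nT_yY$. So $\Theta(v)(y)\ne0$ whenever $v(y)\ne0$.

For general $k$, an element $x\in O$ acts on $T_Q$ as it does on $Q$. The identity $\langle xv,p\rangle=\langle v,xp\rangle$ and Serre duality then give $\Theta(xv)\equiv x\Theta(v)$ modulo $\mathfrak m^k$. This holds for all $k$ and $\sigma$. Since $O$ is reduced and each of its components contains some $y_\sigma$, we conclude that $\Theta(xv)=x\Theta(v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{diag}]
The maps $\Theta$ glue to a map $\Omega^n_Y\to\cO_Y$ that is nonzero on every component. By Lemma~\ref{poly}, it is an isomorphism over $U$. So for a smooth chart $s$ there is a volume form $v$ on $U_s$ with
\begin{equation}\label{unit}
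\Theta(v)=1 .
\end{equation}
This means that the canonical map $\Delta\to\Delta_s=\colim\Gamma_{me}$ factors through an object of $\Ind\cP$. By compactness of $\Delta$, some $s^m\colon\Delta\to\Gamma_{me}$ factors through $\cP$. Applying powers of $1\times\phi$, we see that $s^m$ vanishes on every $\Gamma_d$ in $\cB/\cP$. Hence $\Delta_s\in\Ind\cP$, so $\Delta_s=\lambda_s$, and
\[
HH^*(\cF_s)=\Hom^*(\Delta_s,\Delta_s)=\Hom^*(\Delta,\Delta_s)=H^*_{(s)} .
\]
The middle equality holds because $s$ is central in $H^*$, so that the maps in the inverse system $\hom(\Gamma_{me},\Delta_s)$ are isomorphisms.
\end{proof}

\section{The Azumaya property}\label{sec:az}

Fix a smooth chart $s$, and let $O=O_s$. By \S\ref{sec:glue}, $A=\hom(L_s,L_s)$ is a dg algebra over $O$, and its unit map is the one given by $i$. Put
\[
O^e=O\otimes_\Lambda O,\qquad A^e=A\otimes_\Lambda A^{op},\qquad A^e_O=A\otimes_OA^{op}.
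\]
We call $A$ \emph{separable} over $O$ if the multiplication $\mu\colon A\otimes_OA\to A$ has an $A^e_O$-linear section. Note that we do not yet know that $H^*(A)$ is finitely generated over $O$.

\subsection{Separability}
\begin{lemma}\label{sep}
The object $L_s$ generates $\cD_s$, and $A$ is separable over $O$.
\end{lemma}

\begin{proof}
Lemma~\ref{trace}, followed by $\Phi$, gives a natural map $\kappa\colon\tr(\Psi)[-n]\to\hom(\id,\Psi)$. We apply it to endofunctors of $\cD_s$; extending them to $\cD$ through $\lambda_s$ changes neither side. By \eqref{unit}, $\kappa(i_*v)=1$.

The functor $\hom(L_s,-)\otimes_OL_s$ has trace $HH_*(O,A)$. So $i_*v$ lifts along the counit from this functor to the identity. By naturality of $\kappa$, the counit has a section. Hence $L_s$ generates and $\cD_s=D(A)$, and $\mu$ has an $A^e$-linear section. The bimodule $A\otimes_OA=A^e\otimes_{O^e}O$ is perfect because $O$ is smooth. So $A$ is also perfect over $A^e$.

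It remains to find a section that is linear over $A^e_O$. Write $M^!=\hom_{A^e}(M,A^e)$. Contraction with the volume form $v$ is an isomorphism of $O$-modules $\hom_{O^e}(O,O^e)[n]\to O$. It induces an isomorphism $c\colon(A\otimes_OA)^![n]\to A\otimes_OA$. Contraction with $i_*v$ is then the composite
\[
\epsilon\colon A^![n]\xrightarrow{\ \mu^!\ }(A\otimes_OA)^![n]\xrightarrow{\ c\ }A\otimes_OA\xrightarrow{\ \mu\ }A
\]
(compare~\cite{BD}). If $M$ is an $A^e_O$-module, then so is $M^!$, functorially in $M$. All three arrows are $A^e_O$-linear, so it suffices to show that $\epsilon$ is a quasi-isomorphism.

Since $A$ is perfect over $A^e$, the transformation $\kappa$ is induced by a bimodule map $k\colon A[-n]\to A^!$. The equation $\kappa(i_*v)=1$ says that $\epsilon\circ k^!=\pm\id$. So $\epsilon$ is a split epimorphism over $A^e$, and $\epsilon^!$ is a split monomorphism. Up to shift, $\epsilon^!$ is given by the same composite with $c^!$ in place of $c$. The maps $c$ and $c^!$ are induced by isomorphisms between the same two invertible $O$-modules, so they differ by a unit of $O$. Thus $\epsilon$ is also a split monomorphism, and hence an isomorphism.
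\end{proof}

Let $Z=\hom_{A^e_O}(A,A)$ be the center of $A$ over $O$. By Lemma~\ref{separable}(a), its fibers are concentrated in degree zero.

\begin{lemma}\label{rank}
At each generic point of $Y$, the complex $Z$ has rank one and the module $H^k$ has rank $\binom nk$.
\end{lemma}

\begin{proof}
We have $\hom_{A^e}(A,A)=\hom_{A^e_O}(A\otimes_{O^e}O,A)$. The Postnikov filtration of $O\otimes_{O^e}O$ gives this complex a finite filtration with graded pieces $Z\otimes_O\wedge^kT_O[-k]$. At a generic point, the $k$-th piece lies in degree $k$. By Proposition~\ref{diag}, $H^k_{(s)}$ is therefore generically isomorphic to $Z\otimes\wedge^kT_O$. For $k=0$ we have $H^0_{(s)}=O$, so $Z$ has rank one.
\end{proof}

\subsection{No point is missing}\label{sec:points}
Nothing so far prevents $\cD_s$ from being supported on a smaller open subset of $U_s$, with complement of codimension at least two. We exclude this by showing that the groups $HF^k(X,\phi^d)$ would then be larger than Lemma~\ref{count} allows.

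\begin{lemma}\label{points}
For every closed point $y\in U_s$, the fiber $A\otimes_Ok(y)$ is nonzero.
\end{lemma}

\begin{proof}
Choose $f_1,\dots,f_n\in R_1$ whose common zero set in $Y$ is finite and contains $y$. Since $R$ is Cohen--Macaulay, it is free over $\Lambda[f_1,\dots,f_n]$. Put $C_m=R/(f_1^m,\dots,f_n^m)$, a perfect graded module. Let $K_{m,d}$ be the kernel of the map induced by $j$,
\[
(C_m)_d\longrightarrow\Hom^0\bigl(\Delta,j(C_m(d))\bigr).
\]

\emph{Upper bound.} We claim that there is a constant $\gamma$ such that
\begin{equation}\label{upper}
\dim K_{m,d}\le\gamma(1+d)^{n-1}\qquad\text{for all }m\ge1,\ d\ge nm .
\end{equation}
The Koszul resolution of $C_m$ gives a spectral sequence that starts from Koszul homology:
\[
E_2^{-p,k}=H_p(f_1^m,\dots,f_n^m;H^k)_d\ \Longrightarrow\ \Hom^{k-p}\bigl(\Delta,j(C_m(d))\bigr).
\]
Here $E_2^{0,0}=(C_m)_d$, and $K_{m,d}$ is the part hit by differentials. So $\dim K_{m,d}\le\sum_{p=2}^n\dim E_2^{-p,p-1}$.

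By Lemma~\ref{rank}, $H^k$ contains a graded free $R$-module $F^k$ of rank $\binom nk$. By Lemma~\ref{count}, $\dim(H^k/F^k)_d$ is at most a constant times $(1+d)^{n-1}$. The sequence $f_1^m,\dots,f_n^m$ is regular on $F^k$. So for $p\ge1$, the Koszul homology of $H^k$ injects into that of $H^k/F^k$. In degree $d$, the latter is a subquotient of $\binom np$ copies of $(H^k/F^k)_{d-pm}$. This proves \eqref{upper}.

\emph{Lower bound.} Suppose that $A\otimes_Ok(y)=0$. Choose a homogeneous multiple $g$ of $s$ that is nonzero at $y$ and vanishes at the other common zeros of the $f_i$. Then $C_1[1/g]$ corresponds to a finite length $O$-module supported at $y$, which acts by zero on $\cD_s=D(A)$. In other words, $\Phi j(C_1[1/g])=0$.

The object $j(C_1[1/g])$ is built from $\Delta_s$, so it lies in $\Ind\cP$ by Proposition~\ref{diag}. It is therefore zero. By compactness, $j$ sends $g^a\colon C_1\to C_1(a\deg g)$ to zero for some $a$. The same $a$ works for all grading shifts of $C_1$.

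The powers of the ideal $(f_1,\dots,f_n)$ filter $C_m$ in at most $nm$ steps, and the graded pieces are direct sums of shifts of $C_1$. By the long exact sequences, $g^{anm}$ induces the zero map on $\Hom^0(\Delta,j(C_m(d)))$ for every $d$.

Choose $\ell\in R_1$ with $\ell(y)\ne0$, and put $d=nm(1+a\deg g)$. The $m^n$ elements
\[
g^{anm}\,\ell^{\,nm-\sum b_i}f_1^{b_1}\cdots f_n^{b_n},\qquad0\le b_i<m,
\]
then lie in $K_{m,d}$. They are linearly independent after localization at $y$, because $g$ and $\ell$ are units there and the $f_i$ form a regular sequence. So \eqref{upper} bounds $m^n$ by a constant times $m^{n-1}$, which is false for large $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{azumaya}]
By Lemma~\ref{sep}, $A$ is a compact object of $D(A^e_O)$. The quotient of $D(A^e_O)$ by the subcategory that it generates is $D(A')$, for a map of $O$-algebras $A^e_O\to A'$ with $A'\otimes_{A^e_O}A'=A'$. The formation of $A'$ commutes with base change. The algebra $A^e_O$ is separable, and tensoring its splitting with $A'$ on both sides shows that $A'$ is separable.

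By Lemma~\ref{separable}(a), a geometric fiber of $A$ is a product of graded matrix algebras. Such an algebra generates its bimodules exactly when there is at most one factor. This is the case at the generic points, by Lemma~\ref{rank}. So $A'$ vanishes generically, and $A'=0$ by Lemma~\ref{separable}(b). Thus $D(A^e_O)\simeq D(Z)$, and every geometric fiber of $A$ has at most one factor.

If the fiber of $A$ at a prime $\mathfrak p$ were zero, the unit would already vanish over a dense open subset of $\Spec O/\mathfrak p$, contrary to Lemma~\ref{points}. So every fiber has exactly one factor. Hence $O\to Z$ is an isomorphism on all fibers, and therefore an isomorphism. We conclude that $A\otimes_OA^{op}$ is Morita equivalent to $O$. By~\cite[Proposition 1.5]{Toe}, a Morita invertible $O$-algebra is a derived Azumaya algebra.
\end{proof}

\part{Appendix}
\appendix

\section{Separable dg algebras}

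The following lemma is in the spirit of~\cite{NeeS,Ram}.

\begin{lemma}\label{separable}
Let $O$ be a smooth $\Lambda$-algebra, and $S$ a separable dg algebra over $O$ with center $Z$.
\begin{itemize}
\item[(a)] Each geometric fiber of $S$ is a finite product of graded matrix algebras. The corresponding fiber of $Z$ lies in degree zero, and its dimension is the number of factors.
\item[(b)] If $S$ vanishes at all generic points, then $S=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The center commutes with base change, because $S$ is a summand of the free bimodule. So for (a) we may work over an algebraically closed field. By the K\"unneth formula, $H^*(S)$ is a separable algebra in the classical sense. It is therefore finite-dimensional and semisimple, and so a product of graded matrix algebras. Homogeneous primitive idempotents split the module $S$ into objects with one-dimensional total endomorphism space. Any two of these are orthogonal or differ by a shift. This proves (a).

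For (b), suppose that $Z\ne0$, and let $\mathfrak p$ be minimal among the primes with $Z_{\mathfrak p}\ne0$. Its height $h$ is positive, and the cohomology of $Z_{\mathfrak p}$ is $\mathfrak p$-power torsion. Since $O_{\mathfrak p}$ is regular,
\[
\hom(k(\mathfrak p),Z_{\mathfrak p})\simeq Z\otimes k(\mathfrak p)[-h],
\]
and this lies in degree $h$ by (a). By induction on length, so does each $\hom(O_{\mathfrak p}/\mathfrak p^k,Z_{\mathfrak p})$. The colimit of these complexes is $Z_{\mathfrak p}$. Hence $H^0(Z_{\mathfrak p})=0$, which is impossible for a nonzero unital algebra. So $Z=0$, and $S=0$.
\end{proof}

\section{Top polyvector fields on the mirror}

\begin{lemma}\label{poly}
An $\cO_Y$-linear map $\Theta\colon\Omega^n_Y\to\cO_Y$ that is nonzero on every component of $Y$ is an isomorphism over $U$.
\end{lemma}

\begin{proof}
We first check that $Y$ has only normal crossings in codimension one. The closure in $\Proj R_\phi$ of a singular point of codimension one contains an $(n-1)$-dimensional stratum of the special fiber. By Theorem~\ref{BH}(c), exactly two components meet along it. At a general point of the stratum, the family therefore has the formal equation $xx'=g(q,z_2,\dots,z_n)$. Its generic fiber is singular in codimension one only if $g=0$.

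Let $\Omega$ generate $\omega_Y\cong\cO_Y$. The function $\Theta(\Omega)$ is regular on $U$. At a normal crossing point, take \'etale coordinates with $xx'=0$, and put $dz=dz_2\wedge\dots\wedge dz_n$. The regular function $\Theta(dx\wedge dz)$ vanishes on the branch $x=0$, so it is divisible by $x$. On the branch $x'=0$, the form $\Omega$ is a unit times $x^{-1}dx\wedge dz$. So $\Theta(\Omega)$ is regular on this branch, and by symmetry on the other.

Thus $\Theta(\Omega)$ is regular in codimension one on the normalization of $Y$, which is projective. It is therefore constant on each component, and the constants are nonzero by assumption.
\end{proof}

\begin{thebibliography}{AFOOO}

\bibitem[Abo10]{Abo} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).

\bibitem[Abo15]{AboV} M. Abouzaid, \emph{Symplectic cohomology and Viterbo's theorem}, in Free loop spaces in geometry and topology, EMS, 2015.

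\bibitem[AFOOO]{AFOOO} M. Abouzaid, K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

\bibitem[AS10]{AS} M. Abouzaid and I. Smith, \emph{Homological mirror symmetry for the 4-torus}, Duke Math. J. 152 (2010).

\bibitem[BH26]{BH} S. Bai and S. Haney, \emph{On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720. We number its introduction as \S1.

\bibitem[BIK08]{BIK} D. Benson, S. Iyengar and H. Krause, \emph{Local cohomology and support for triangulated categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[BD19]{BD} C. Brav and T. Dyckerhoff, \emph{Relative Calabi--Yau structures}, Compos. Math. 155 (2019).

\bibitem[Del71]{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Fuk25]{Fuk} K. Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, SIGMA 21 (2025), 031.

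\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem[Gan13]{GanT} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.

\bibitem[Gan16]{Gan} S. Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem[GHHPS]{GHHPS} S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano and N. Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272.

\bibitem[GP20]{GP} S. Ganatra and D. Pomerleano, \emph{Symplectic cohomology rings of affine varieties in the topological limit}, Geom. Funct. Anal. 30 (2020).

\bibitem[GS19]{GS} M. Gross and B. Siebert, \emph{Intrinsic mirror symmetry}, arXiv:1909.07649.

\bibitem[HK25]{HK} P. Hacking and A. Keating, \emph{Homological mirror symmetry for projective K3 surfaces}, arXiv:2503.05680.

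\bibitem[Hei12]{Hein} D. Hein, \emph{The Conley conjecture for irrational symplectic manifolds}, J. Symplectic Geom. 10 (2012).

\bibitem[JYZ23]{JYZ} M. Jeffs, Y. Yao and Z. Zhao, \emph{Fixed point Floer cohomology and closed-string mirror symmetry for nodal curves}, arXiv:2307.08180.

\bibitem[Kon95]{Kon} M. Kontsevich, \emph{Homological algebra of mirror symmetry}, Proc. ICM (Z\"urich, 1994), Birkh\"auser, 1995.

\bibitem[Kru26]{Kru} R. Krutowski, \emph{On commutativity of the pair-of-pants product in Floer theory}, arXiv:2612.02002.

\bibitem[McL19]{McL} M. McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. 23 (2019).

\bibitem[Nee92]{Nee} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992).

\bibitem[Nee18]{NeeS} A. Neeman, \emph{Separable monoids in $D_{qc}(X)$}, J. Reine Angew. Math. 738 (2018).

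\bibitem[PS15]{PS} T. Perutz and N. Sheridan, \emph{Automatic split-generation for the Fukaya category}, arXiv:1510.03848.

\bibitem[Pom21]{Pom} D. Pomerleano, \emph{Intrinsic mirror symmetry and categorical crepant resolutions}, arXiv:2103.01200.

\bibitem[Ram23]{Ram} M. Ramzi, \emph{Separability in homotopical algebra}, preprint, 2023.

\bibitem[Rob98]{Rob} P. Roberts, \emph{Multiplicities and Chern classes in local algebra}, Cambridge Univ. Press, 1998.

\bibitem[Sei14]{SeiF} P. Seidel, \emph{Abstract analogues of flux as symplectic invariants}, M\'em. Soc. Math. Fr. 137 (2014).

\bibitem[Sei15]{SeiQ} P. Seidel, \emph{Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. 236 (2015).

\bibitem[She15]{She} N. Sheridan, \emph{Homological mirror symmetry for Calabi--Yau hypersurfaces in projective space}, Invent. Math. 199 (2015).

\bibitem[Sol20]{Sol} J. Solomon, \emph{Involutions, obstructions and mirror symmetry}, Adv. Math. 367 (2020).

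\bibitem[Sta96]{Sta} R. Stanley, \emph{Combinatorics and commutative algebra}, 2nd ed., Birkh\"auser, 1996.

\bibitem[Ste76]{Ste} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[To\"e12]{Toe} B. To\"en, \emph{Derived Azumaya algebras and generators for twisted derived categories}, Invent. Math. 189 (2012). Numbering as in arXiv:1002.2599.

\bibitem[Ton18]{Ton} D. Tonkonog, \emph{The closed-open string map for $S^1$-invariant Lagrangians}, Algebr. Geom. Topol. 18 (2018).

\end{thebibliography}

\end{document}
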